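\documentclass[12pt]{amsproc}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{enumerate}

\def\CC{{\mathbb C}}
\def\GG{{\mathbb G}_{\mathrm m}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\Qbar{{\overline{\mathbb Q}}}
\def\Dcal{{\mathcal D}}
\def\Fcal{{\mathcal F}}
\def\Ocal{{\mathcal O}}
\def\gfrak{{\mathfrak g}}
\def\SL{\mathrm{SL}}
\def\GL{\mathrm{GL}}
\def\Ad{\mathrm{Ad}}
\def\rs{\mathrm{rs}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem{rem}{Remark}

\begin{document}

\title[Uniform independence of eigenvalues]{A uniform independence theorem for eigenvalues in Zariski dense subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an almost simple complex algebraic group and $\Sigma$ a finite symmetric set which contains $1$ and generates a Zariski dense subgroup. We prove that some word in $\Sigma$, of length bounded in terms of $G$ alone, generates a Zariski dense subgroup of a maximal torus. The probability that a random word fails to do so decays at an exponential rate depending only on $G$ and $|\Sigma|$. For almost simple groups this is a uniform version of a theorem of Prasad and Rapinchuk.
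\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $G$ be a connected almost simple algebraic group over $\CC$ and $\Gamma$ a finitely generated Zariski dense subgroup. One expects the eigenvalues of a typical element of $\Gamma$ to satisfy no multiplicative relations except those which hold throughout $G$. Equivalently, the powers of the element should be Zariski dense in a maximal torus. Prasad and Rapinchuk proved that such elements exist (see \cite{PR1}), and used them to study lengths of closed geodesics on locally symmetric spaces (see \cite{PR2}).

Sieve methods later showed that these elements are abundant. Rivin \cite{Rivin} and Jouve--Kowalski--Zywina \cite{JKZ} studied the splitting field of a random word in an arithmetic group, and Lubotzky--Rosenzweig \cite{LR} did so for arbitrary finitely generated linear groups in characteristic zero. It follows from their work that a random word in $\Gamma$ has an unexpected relation with exponentially small probability. These arguments work at primes where $\Gamma$ has large image, and their constants depend on $\Gamma$ and its generators.

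For several other properties one has bounds which depend only on $G$. By the escape lemma of Eskin--Mozes--Oh \cite{EMO}, a word of bounded length avoids any given proper subvariety, and Becker--Breuillard \cite{BB} proved that random words do so at a uniform exponential rate. Breuillard \cite{Br1,Br2} found free generators among the words of bounded length. Escape from subvarieties does not settle the corresponding question for eigenvalues, because the exponents in a relation are not bounded in advance and the elements which satisfy some relation form a Zariski dense union of infinitely many hypersurfaces. In this paper we answer that question.

Fix a maximal torus $T$ of $G$ and let $\Lambda$ be a subgroup of $\CC^\times$. The \emph{rank} of $\Lambda$ is $\dim_\QQ\Lambda\otimes\QQ$. The semisimple part of an element $g\in G$ is conjugate to some $t\in T$. We call $g$ \emph{independent modulo $\Lambda$} if
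\begin{equation*}
\chi(t)\notin\Lambda\quad\text{for every nontrivial character $\chi$ of $T$.}
\end{equation*}
For $\Lambda=\{1\}$ this says that $g$ generates a Zariski dense subgroup of a maximal torus. For $g\in\SL_d(\CC)$ with eigenvalues $\lambda_1,\ldots,\lambda_d$, it says that $\lambda_1^{e_1}\cdots\lambda_{d-1}^{e_{d-1}}\in\Lambda$ only when all the integers $e_i$ vanish.

We call a finite set $\Sigma\subset G$ a \emph{dense generating set} if $1\in\Sigma=\Sigma^{-1}$ and $\Sigma$ generates a Zariski dense subgroup. We write $\Sigma^\ell$ for the set of products of $\ell$ of its elements. Our main result is as follows.

\begin{thm}\label{MainThm}
Let $\Sigma$ be a dense generating set of $G$ and let $\Lambda\subset\CC^\times$ be a subgroup of rank at most $s$.
\begin{enumerate}[(a)]
\item There is an integer $L$, depending only on $G$ and $s$, such that $\Sigma^L$ contains an element which is independent modulo $\Lambda$.
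\item There are $C,c>0$, depending only on $G$, $s$ and $|\Sigma|$, such that a product of $\ell$ elements of $\Sigma$, chosen independently and uniformly, is independent modulo $\Lambda$ with probability at least $1-Ce^{-c\ell}$.
\end{enumerate}
\end{thm}

No restriction is placed on the field generated by the entries of $\Sigma$. In fact very little of the group structure of $\Gamma$ is needed: we show in Theorem \ref{Products} that the product $AB$ of any two Zariski dense \emph{subsets} of $G$ contains an element which is independent modulo $\Lambda$. We do not compute the constants, and our method does not cover semisimple groups with several simple factors.

The proof reduces the infinitely many possible relations to a single algebraic condition. Fix a large integer $M$ and consider the $M^2$ products $g_ih_j$ formed from $2M$ elements of $G$. To each product we attach the finite set of its conjugates in $T$. The resulting configurations fill out a subvariety of $T^{M^2}$ whose dimension is only linear in $M$, and on which the Weyl group acts separately in each factor. In Section \ref{Diophantine} we prove that, on such a variety, the points with a relation in every factor are not Zariski dense. The tools are a height inequality of Habegger \cite{Hab1} and the lower bound of Amoroso--David \cite{AD} for the essential minimum. It follows that the tuples for which every $g_ih_j$ has a relation lie on one fixed hypersurface of $G^{2M}$. In Section \ref{Main} we escape from this hypersurface.

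\section{Preliminaries}\label{Preliminaries}

\subsection{Review of semisimple conjugacy classes.}
We refer to \cite{Steinberg} for the facts in this subsection. Let $r$ be the rank of $G$ and $W$ its Weyl group. We take $G$ and $T$ to be defined over $\Qbar\subset\CC$, and we fix an isomorphism $T=\GG^r$, which identifies the characters of $T$ with $\ZZ^r$. Since $G$ is almost simple, $W$ acts irreducibly and nontrivially on $\RR^r$. The span of the vectors $\sigma a-a$, for a fixed $a$ and all $\sigma\in W$, is stable under $W$. Therefore
\begin{equation}\label{Span}
\{\sigma a-a:\sigma\in W\}\ \text{ spans }\RR^r\text{ for every nonzero }a\in\RR^r.
\end{equation}

An element of $T$ is \emph{regular} if no root is trivial on it. The conjugates of these elements form a dense open subset $G^\rs$ of $G$. Two elements of $T$ are conjugate exactly when they lie in one $W$-orbit, so independence modulo $\Lambda$ is well defined. If $G$ is simply connected, then $W$ acts freely on the regular elements, and
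\begin{equation}\label{Cover}
\{(g,t)\in G^\rs\times T: g\text{ is conjugate to }t\}\longrightarrow G^\rs
\end{equation}
is a finite \'etale $W$-torsor. It is connected, since it is the image of the map $(h,t)\mapsto(hth^{-1},t)$ on pairs with $t$ regular.

We write $\Dcal_\Lambda$ for the set of elements of $G$ which are not independent modulo $\Lambda$. An isogeny changes the character lattice only by a finite index. Hence the inverse image of $\Dcal_\Lambda$ in the simply connected cover of $G$ is the corresponding set for that cover.

\subsection{Review of heights on tori.}
Let $h$ be the absolute logarithmic Weil height on $\Qbar$. For $P=(x_1,\ldots,x_N)\in\GG^N(\Qbar)$ and $b\in\ZZ^N$ put $h(P)=\sum_l h(x_l)$ and $P^b=\prod_l x_l^{b_l}$. Let $\|\cdot\|$ denote the maximum norm on $\RR^N$. The function $b\mapsto h(P^b)$ is homogeneous, subadditive and bounded by $\|b\|h(P)$. It therefore extends to a seminorm $h_P$ on $\RR^N$, and
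\begin{equation}\label{Seminorm}
h_P(\psi)\leq\|\psi\|\,h(P)\qquad(\psi\in\RR^N).
\end{equation}

Let $X\subset\GG^N$ be an irreducible closed subvariety over $\Qbar$. A sequence in $X(\Qbar)$ is \emph{generic} if each proper closed subset of $X$ contains only finitely many of its terms. There are only countably many closed subsets over $\Qbar$, so every Zariski dense subset of $X(\Qbar)$ contains a generic sequence.

The \emph{essential minimum} $\mu^{\mathrm{ess}}(X)$ is the infimum of the numbers $\eta$ for which the points of height at most $\eta$ are Zariski dense in $X$. For $X\neq\GG^N$, let $\omega(X)$ be the least degree of a nonzero polynomial over $\Qbar$ which vanishes on $X$.

\begin{thm}[Amoroso--David \cite{AD}; see also \cite{AV}]\label{ADThm}
There is a constant $c(N)>0$ such that
\begin{equation*}
\mu^{\mathrm{ess}}(X)\geq c(N)\,\omega(X)^{-2}
\end{equation*}
for every irreducible closed $X\subsetneq\GG^N$ over $\Qbar$ which is not contained in a translate of a proper subtorus.
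\end{thm}

The bound in these references is $\omega(X)^{-1}$ up to a constant and a power of a logarithm, for a height which is at most ours. The weaker form above is all that we need.

\subsection{Review of free subgroups.}
The next result is used only for the exponential rate in Theorem \ref{MainThm}(b).

\begin{thm}[Breuillard \cite{Br1,Br2}]\label{Tits}
For every $d$ there is an integer $L_0$ with the following property. If a finite set $\Sigma\subset\GL_d(\CC)$ with $1\in\Sigma=\Sigma^{-1}$ generates a group which is not virtually solvable, then $\Sigma^{L_0}$ contains two elements which freely generate a free group.
\end{thm}

By Kesten's theorem \cite{Kesten}, the average of $a^{\pm1}$ and $b^{\pm1}$ has norm $\sqrt3/2$ in the regular representation of the free group on $a,b$. Since $2-\sqrt3>1/4$, whenever this group acts freely on a set $Y$ we have
\begin{equation}\label{KestenIneq}
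\max\bigl(\|av-v\|_2,\|bv-v\|_2\bigr)\geq\tfrac12\|v\|_2\qquad(v\in\ell^2(Y)).
\end{equation}

\section{A Diophantine result.}\label{Diophantine}

In this section all varieties are defined over $\Qbar$. For an irreducible closed $X\subset\GG^N$, let $\Omega_X$ be the space of rational $1$-forms on $X_\CC$. It is a vector space of dimension $\dim X$ over $\CC(X)$. For $\psi\in\RR^N$ put
\begin{equation*}
\theta(\psi)=\sum_{l=1}^N\psi_l\,\frac{dx_l}{x_l}\in\Omega_X.
\end{equation*}

The first lemma is essentially due to Habegger \cite{Hab1}, and so is the use of Siu's criterion in its proof. We prove it in the form needed here, estimating a degree by an integral in the manner of K\"uhne \cite{Kuhne}.

\begin{lem}\label{HeightIneq}
Let $X\subset\GG^N$ be irreducible and closed of dimension $n\geq1$. Suppose that $\psi_1,\ldots,\psi_n\in\RR^N$ are such that $\theta(\psi_1),\ldots,\theta(\psi_n)$ is a basis of $\Omega_X$. Then there are $c_1,c_2>0$ and a dense open $U\subset X$ such that
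\begin{equation*}
\sum_{i=1}^n h_P(\psi_i)\geq c_1h(P)-c_2\qquad\text{for all }P\in U(\Qbar).
\end{equation*}
\end{lem}

\begin{proof}
For each integer $q\geq1$ choose $b_i\in\ZZ^N$ with $\|b_i-q\psi_i\|\leq1$. Let $\delta_q$ be the degree of the map $\phi_q=(x^{b_1},\ldots,x^{b_n}):X\to\GG^n$, with $\delta_q=0$ if $\phi_q$ is not dominant. The form
\begin{equation*}
\frac1{2\pi q}\,e^{-\pi(\log|y|)^2/q^2}\,\frac{\sqrt{-1}}2\,\frac{dy\wedge d\bar y}{|y|^2}
\end{equation*}
has total mass $1$ on $\CC^\times$. Pull back the product of $n$ copies of it by $\phi_q$ and integrate over the smooth locus of $X(\CC)$. This gives
\begin{equation*}
\frac{(2\pi)^n\delta_q}{q^n}=\int\ \bigwedge_{i=1}^n e^{-\pi\langle b_i/q,\,\log|x|\rangle^2}\,\frac{\sqrt{-1}}2\,\theta(b_i/q)\wedge\overline{\theta(b_i/q)}.
\end{equation*}
The integrands are nonnegative and converge pointwise as $q\to\infty$. By hypothesis the limit is positive on a nonempty open set. Fatou's lemma gives $\delta_q\gg q^n$ for large $q$. Here and in the next paragraph, implied constants are independent of $q$.

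Let $\overline X$ be the closure of the graph of $\phi_q$ in $(\PP^1)^N\times(\PP^1)^n$. Let $H$ and $D$ be the pullbacks to $\overline X$ of $\Ocal(1,\ldots,1)$ from the first and second factors. Both are nef, and $(D^n)=n!\,\delta_q\gg q^n$. The number $(D^{n-1}\cdot H)/(n-1)!$ is the sum of the degrees of the maps $X\to\GG^n$ given by one coordinate $x_l$ and all but one of the $x^{b_i}$. A fibre of such a map is cut out on $X$ by one linear equation and $n-1$ equations of degree $O(q)$. By B\'ezout's theorem, $(D^{n-1}\cdot H)\ll q^{n-1}$. Hence there is a rational $\alpha>0$, independent of $q$, such that $(D^n)>n\alpha q\,(D^{n-1}\cdot H)$ for large $q$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, this inequality implies that $D-\alpha qH$ is big.

Fix such a $q$ with $\alpha q>n$. A multiple of $D-\alpha qH$ has a nonzero section, and away from its zeros the associated height is bounded below. On a dense open subset of $X$ we obtain, using \eqref{Seminorm},
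\begin{equation*}
\alpha q\,h(P)-O(1)\leq\sum_i h(P^{b_i})\leq q\sum_i h_P(\psi_i)+n\,h(P).
\end{equation*}
This proves the lemma with $c_1=\alpha-n/q$.
\end{proof}

The second lemma deals with points of bounded height. It combines Dirichlet approximation with a lower bound for the essential minimum, as was done by Habegger \cite{Hab2} and Viada \cite{Viada}.

\begin{lem}\label{Small}
Let $X\subset\GG^N$ be irreducible and closed of dimension $n\geq1$, and assume that no nontrivial character is constant on $X$. Let $\rho\geq1$ and $e>(2\rho+1)n$ be integers. Let $\psi_1,\ldots,\psi_e\in\RR^N$ have norm $1$, and assume that
\begin{enumerate}[(i)]
\item each $\psi_i$ has at most $\rho$ nonzero coordinates;
\item each $\psi_i$ has a coordinate equal to $\pm1$ at which all the other $\psi_j$ vanish.
\end{enumerate}
Then there is no generic sequence $(P_k)$ in $X(\Qbar)$ such that $h(P_k)$ is bounded and $h_{P_k}(\psi_i)\to0$ for every $i$.
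\end{lem}

\begin{proof}
Suppose that $(P_k)$ is such a sequence, with $h(P_k)\leq B$. Let $Q\geq2$ be an integer; implied constants will be independent of $Q$. By (i) and Dirichlet's theorem, there are integers $1\leq q_i\leq Q^\rho$ and vectors $b_i\in\ZZ^N$ with $\|b_i-q_i\psi_i\|\leq1/Q$. Then $\|b_i\|\leq2Q^\rho$. At the coordinate given by (ii), the vector $b_i$ has entry $\pm q_i$ and the other $b_j$ vanish. Thus $b_1,\ldots,b_e$ are linearly independent.

Let $V\subset\GG^e$ be the closure of the image of $X$ under $(x^{b_1},\ldots,x^{b_e})$. It is irreducible, and it is proper because $n<e$. No nontrivial character is constant on $V$, so Theorem \ref{ADThm} applies to it. By \eqref{Seminorm},
\begin{equation*}
h(P_k^{b_i})\leq q_i\,h_{P_k}(\psi_i)+B/Q.
\end{equation*}
The images of the $P_k$ form a generic sequence in $V$. Letting $k\to\infty$ gives $\mu^{\mathrm{ess}}(V)\leq eB/Q$.

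The polynomials of degree at most $R$ in $e$ variables form a space of dimension greater than $R^e/e!$. They pull back to Laurent polynomials with exponents of norm at most $2RQ^\rho$. The restrictions of these to $X$ span a space of dimension $O((RQ^\rho)^n)$. Comparing dimensions shows that
\begin{equation*}
\omega(V)\ll Q^{\gamma},\qquad\text{where }\gamma=\frac{\rho n}{e-n}<\frac12.
\end{equation*}
Theorem \ref{ADThm} now gives $Q^{-2\gamma}\ll Q^{-1}$, which is false for large $Q$.
\end{proof}

We apply these lemmas in $T^m=\GG^{rm}$, on which $W^m$ acts factor by factor. A vector in $\RR^{rm}$ is regarded as $m$ \emph{blocks}, each in $\RR^r$. For $X\subset T^m$ and $I\subset\{1,\ldots,m\}$, let $X_I$ be the closure of the projection of $X$ to $T^I$.

\begin{dfn}
A closed subvariety $X\subset T^m$ is \emph{symmetric} if it is irreducible, it is stable under $W^m$, and each of its $m$ projections to $T$ is nonconstant.
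\end{dfn}

\begin{dfn}
A point $(t_1,\ldots,t_m)\in T^m$ is \emph{$s$-special} if there are nontrivial characters $\chi_1,\ldots,\chi_m$ of $T$ such that $\chi_1(t_1),\ldots,\chi_m(t_m)$ generate a group of rank at most $s$.
\end{dfn}

Fix an integer $s\geq0$ and put
\begin{equation*}
\rho=(s+1)r,\qquad\kappa=2\rho+s+1.
\end{equation*}

\begin{lem}\label{Spanning}
Let $X\subset T^m$ be symmetric of dimension $n$.
\begin{enumerate}[(a)]
\item No nontrivial character of $T^m$ is constant on $X$.
\item Assume that $m>\kappa n$, and that $|I|\leq\kappa\dim X_I$ for every proper subset $I$ of $\{1,\ldots,m\}$. Let $J$ be a set of at most $s$ indices. For each $i\notin J$, let $\psi_i\in\RR^{rm}$ be a vector whose $i$th block is nonzero and whose blocks outside $J\cup\{i\}$ vanish. Then the forms $\theta(\psi_i)$ span $\Omega_X$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Omega_i\subset\Omega_X$ be spanned by the $\theta(\psi)$ with $\psi$ supported in the $i$th block. In characteristic zero we have $\dim\sum_{i\in I}\Omega_i=\dim X_I$. The group $W^m$ acts semilinearly on $\Omega_X$, and $\theta$ is equivariant. Let $W_i$ be the $i$th factor of $W^m$. By \eqref{Span}, if the $i$th block of $\psi$ is nonzero, then
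\begin{equation}\label{Differences}
\{\sigma\theta(\psi)-\theta(\psi):\sigma\in W_i\}\ \text{ spans }\ \Omega_i.
\end{equation}
As $\Omega_i\neq0$, it follows that $\theta(\psi)\neq0$ for every $\psi\neq0$. This proves (a).

For (b), write $\theta_i=\theta(\psi_i)$. Let $I_1$ be the set of $i\notin J$ such that $\theta_i$ has a nonzero coefficient in some $\CC(X)$-linear relation among these forms. Let $I_0$ consist of the remaining $i\notin J$. If $E$ is the span of the $\theta_i$ with $i\in I_1$, then all the $\theta_i$ together span a space of dimension $\dim E+|I_0|$.

Let $i\in I_1$. No relation involves an index in $I_0$, so $E$ is already spanned by the $\theta_j$ with $j\in I_1\setminus\{i\}$. These forms are fixed by $W_i$, because the $i$th block of $\psi_j$ vanishes. Therefore $E$ is stable under $W_i$. Since it contains $\theta_i$, it contains $\Omega_i$ by \eqref{Differences}. We conclude that $\dim X_{I_1}\leq\dim E$.

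Suppose that the $\theta_i$ do not span $\Omega_X$. Then $\dim X_{I_1}\leq n-1-|I_0|$. In particular $I_1$ is a proper subset of $\{1,\ldots,m\}$, and so
\begin{equation*}
m=|I_1|+|I_0|+|J|\leq\kappa(n-1-|I_0|)+|I_0|+s\leq\kappa n.
\end{equation*}
This contradicts the assumption $m>\kappa n$.
\end{proof}

\begin{thm}\label{NonDense}
Let $X\subset T^m$ be symmetric, with $m>\kappa\dim X$. Then the $s$-special points of $X(\CC)$ are not Zariski dense in $X$.
\end{thm}

\begin{proof}
Suppose that they are dense. If $P$ is $s$-special, then so is every point of the smallest algebraic subgroup containing $P$, since these points satisfy every multiplicative relation that $P$ satisfies. The intersection of this subgroup with $X$ is defined over $\Qbar$, so it is the closure of its algebraic points. Hence the $s$-special points of $X(\Qbar)$ are also dense.

Choose a minimal nonempty set $I$ with $|I|>\kappa\dim X_I$. The variety $X_I$ is symmetric, and $s$-special points project to $s$-special points. After replacing $X$ by $X_I$, we may assume that $X$ satisfies the hypotheses of Lemma \ref{Spanning}(b). Put $n=\dim X\geq1$, and let $(P_k)$ be a generic sequence of $s$-special points in $X(\Qbar)$.

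We first normalize the relations satisfied by $P_k$. Choose characters $\chi_{1,k},\ldots,\chi_{m,k}$ as in the definition. Let $a_{i,k}\in\QQ^{rm}$ be the vector with $\chi_{i,k}/\|\chi_{i,k}\|$ as its $i$th block and zeros elsewhere. The map $b\mapsto P_k^b$ extends to a linear map $\QQ^{rm}\to\Qbar^\times\otimes\QQ$, and the images $v_1,\ldots,v_m$ of the $a_{i,k}$ span a space of dimension at most $s$. Among the bases of this space of the form $(v_j)_{j\in J}$, choose one whose determinant is largest in absolute value; take $J$ empty if the space is zero. By Cramer's rule, $v_i=\sum_{j\in J}c_{ij,k}v_j$ with $c_{ij,k}\in\QQ$ and $|c_{ij,k}|\leq1$. Thus the vectors
\begin{equation*}
\psi_{i,k}=a_{i,k}-\sum_{j\in J}c_{ij,k}\,a_{j,k}\qquad(i\notin J)
\end{equation*}
satisfy $h_{P_k}(\psi_{i,k})=0$.

Pass to a subsequence along which $J$ is constant and each $\psi_{i,k}$ converges to some $\psi_i\in\RR^{rm}$. Both $\psi_i$ and its $i$th block have norm $1$, and its blocks outside $J\cup\{i\}$ vanish. By \eqref{Seminorm},
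\begin{equation}\label{LittleO}
h_{P_k}(\psi_i)\leq\|\psi_i-\psi_{i,k}\|\,h(P_k)=o(1)\,h(P_k).
\end{equation}
By Lemma \ref{Spanning}(b), some $n$ of the forms $\theta(\psi_i)$ are a basis of $\Omega_X$. Lemma \ref{HeightIneq} and \eqref{LittleO} then show that $h(P_k)$ is bounded. Using \eqref{LittleO} again, we find that $h_{P_k}(\psi_i)\to0$ for every $i\notin J$.

The number of vectors $\psi_i$ is
\begin{equation*}
m-|J|>\kappa n-s\geq(2\rho+1)n.
\end{equation*}
Each has at most $\rho$ nonzero coordinates. Each also has a coordinate $\pm1$ in its $i$th block, where the others vanish. In view of Lemma \ref{Spanning}(a), this contradicts Lemma \ref{Small}.
\end{proof}

\begin{rem}
An $s$-special point lies in an algebraic subgroup of codimension at least $m-s>\dim X$, so Theorem \ref{NonDense} is an instance of the Zilber--Pink conjecture. The general theorems of Habegger \cite{Hab1} and Maurin \cite{Maurin} concern the complement of the anomalous locus of $X$, which can be empty for a symmetric variety. Lemma \ref{Spanning} supplies nondegeneracy for just those relations which occur here.
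\end{rem}

\section{Main Theorem}\label{Main}

Keep $s$ and $\kappa$ as in the previous section, and put
\begin{equation*}
M=2\kappa\dim G+1,\qquad m=M^2,\qquad Z=G^M\times G^M.
\end{equation*}
Then $m>\kappa\dim Z$. We write a point of $Z$ as $z=(g_1,\ldots,g_M,h_1,\ldots,h_M)$. For a pair $\alpha=(i,j)$, let $p_\alpha:Z\to G$ be the map $z\mapsto g_ih_j$, and let $Z_\alpha=p_\alpha^{-1}(G^\rs)$. Put $Z^\circ=\bigcap_\alpha Z_\alpha$.

\begin{lem}\label{Connected}
Assume that $G$ is simply connected. Then
\begin{equation*}
\widetilde Z=\{(z,(t_\alpha))\in Z^\circ\times T^m: p_\alpha(z)\text{ is conjugate to }t_\alpha\text{ for all }\alpha\}
\end{equation*}
is irreducible.
\end{lem}

\begin{proof}
By \eqref{Cover}, $\widetilde Z$ is an \'etale $W^m$-torsor over the smooth variety $Z^\circ$. It suffices to show that the image of the monodromy $\pi_1(Z^\circ)\to W^m$ contains each factor.

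For distinct $\alpha=(i,j)$ and $\alpha'=(i',j')$, the map $(p_\alpha,p_{\alpha'}):Z\to G^2$ becomes a coordinate projection after an automorphism of $Z$. If $j\neq j'$, use the two products as coordinates in place of $h_j$ and $h_{j'}$. Otherwise use them in place of $g_i$ and $g_{i'}$.

Fix $\alpha$ and put $Z'=\bigcap_{\alpha'\neq\alpha}Z_{\alpha'}$. The preceding paragraph has two consequences. First, the monodromy in the $\alpha$th factor maps onto $W$, because the torsor \eqref{Cover} is connected. Second, the complement of $Z_\alpha\cup Z'$ in $Z$ has codimension at least $2$, so $Z_\alpha\cup Z'$ is simply connected.

The maps from $\pi_1(Z^\circ)$ to $\pi_1(Z_\alpha)$ and $\pi_1(Z')$ are surjective. Let $W'\subset W$ be the image, under the $\alpha$th monodromy, of the kernel of $\pi_1(Z^\circ)\to\pi_1(Z')$. It is a normal subgroup. The surjection $\pi_1(Z^\circ)\to W/W'$ factors through both $\pi_1(Z_\alpha)$ and $\pi_1(Z')$. By van Kampen's theorem it factors through $\pi_1(Z_\alpha\cup Z')=1$, so $W'=W$. The kernel in question has trivial monodromy in every other factor, and the lemma follows.
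\end{proof}

\begin{prop}\label{Box}
There is a nonzero regular function $\Phi$ on $Z$, depending only on $G$ and $s$, with the following property. If $\Lambda$ has rank at most $s$ and $g_ih_j\in\Dcal_\Lambda$ for all $i,j$, then $\Phi(z)=0$.
\end{prop}

\begin{proof}
Since $Z$ is affine, it is enough to show that the points $z$ for which such a group $\Lambda$ exists are not Zariski dense. By Section \ref{Preliminaries} we may assume that $G$ is simply connected.

Let $X$ be the closure of the image of $\widetilde Z$ in $T^m$. It is defined over $\Qbar$, it is stable under $W^m$, and it dominates each factor $T$. By Lemma \ref{Connected} it is irreducible, and therefore symmetric. Moreover $m>\kappa\dim Z\geq\kappa\dim X$. By Theorem \ref{NonDense}, its $s$-special points lie in a proper closed subset $X'$.

If $z\in Z^\circ$ is as in the statement, then every point of $\widetilde Z$ above $z$ maps to an $s$-special point. The inverse image of $X'$ in $\widetilde Z$ has dimension less than $\dim Z$. Thus its image in $Z$, together with $Z\setminus Z^\circ$, is not Zariski dense.
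\end{proof}

\begin{dfn}
A \emph{test space} is a finite dimensional space $\Fcal$ of regular functions on $G$ which is stable under left translation. A set $A\subset G$ is in \emph{general position} for $\Fcal$ if no nonzero element of $\Fcal$ vanishes on all of $A$. For a finitely supported probability measure $\mu$ on $G$, put
\begin{equation*}
\beta_\Fcal(\mu)=\sup_{f\in\Fcal\setminus\{0\}}\mu(\{f=0\}).
\end{equation*}
\end{dfn}

Every regular function on $G$ lies in a test space. We may therefore fix a test space $\Fcal_s$, depending only on $G$ and $s$, such that $\Phi\in\Fcal_s^{\otimes2M}$.

\begin{thm}\label{Products}
Let $\Lambda\subset\CC^\times$ be a subgroup of rank at most $s$.
\begin{enumerate}[(a)]
\item If $A,B\subset G$ are in general position for $\Fcal_s$, and in particular if they are Zariski dense, then $AB$ contains an element which is independent modulo $\Lambda$.
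\item For any finitely supported probability measures $\mu,\nu$ on $G$,
\begin{equation*}
(\mu*\nu)(\Dcal_\Lambda)\leq\bigl(M\beta_{\Fcal_s}(\mu)+M\beta_{\Fcal_s}(\nu)\bigr)^{1/M^2}.
\end{equation*}
\end{enumerate}
\end{thm}

\begin{proof}
We substitute values for the variables of $\Phi$ one at a time. Given a nonzero element of $\Fcal_s^{\otimes j}$, the values of the first variable which make it vanish identically are zeros of some nonzero element of $\Fcal_s$. In case (a) we can therefore choose $g_i\in A$ and $h_j\in B$ with $\Phi(z)\neq0$, and Proposition \ref{Box} gives the result.

In case (b), choose the $g_i$ with law $\mu$ and the $h_j$ with law $\nu$, all independently. The same observation shows that $\Phi(z)=0$ with probability at most $M\beta_{\Fcal_s}(\mu)+M\beta_{\Fcal_s}(\nu)$. For a lower bound we use the convexity argument of K\H{o}v\'ari--S\'os--Tur\'an \cite{KST}. Let $\mathbf 1$ be the indicator function of $\Dcal_\Lambda$. Two applications of Jensen's inequality give
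\begin{equation*}
\begin{aligned}
\mathbb E\prod_{i,j}\mathbf 1(g_ih_j)
&=\mathbb E_{g_1,\ldots,g_M}\Bigl(\mathbb E_h\prod_i\mathbf 1(g_ih)\Bigr)^M\\
&\geq\Bigl(\mathbb E_h\bigl(\mathbb E_g\mathbf 1(gh)\bigr)^M\Bigr)^M
\geq\bigl((\mu*\nu)(\Dcal_\Lambda)\bigr)^{M^2}.
\end{aligned}
\end{equation*}
By Proposition \ref{Box}, the left side is at most the probability that $\Phi(z)=0$.
\end{proof}

It remains to control $\beta_\Fcal$ along a random walk. The next proposition is a form of the anti-concentration theorem of Becker and Breuillard \cite{BB}. For completeness we deduce it from Theorem \ref{Tits}.

\begin{prop}\label{Escape}
Let $\Fcal$ be a test space and $\mu$ the uniform measure on a dense generating set $\Sigma$. There are $C,c>0$, depending only on $G$, $\Fcal$ and $|\Sigma|$, such that $\beta_\Fcal(\mu^{*\ell})\leq Ce^{-c\ell}$ for all $\ell\geq0$.
\end{prop}

\begin{proof}
Put $k=|\Sigma|$ and $\delta=\dim\Fcal$, and let $\Gamma$ be the group generated by $\Sigma$. For a proper closed subgroup $H\subset G$, let $\Pi=k^{-1}\sum_{\sigma\in\Sigma}\sigma$ act on $\ell^2(G/H)$, where $G/H$ carries the counting measure. This operator is self-adjoint, and its spectrum lies in $[-1+2/k,1]$ because $1\in\Sigma$. We have
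\begin{equation}\label{Energy}
\sum_{\sigma\in\Sigma}\|\sigma u-u\|_2^2=2k\,\langle(1-\Pi)u,u\rangle.
\end{equation}
Let $\tau_n\leq1$ be the supremum of $\|\Pi^n\mathbf 1_x\|_2^2$ over all $H$ and all $x\in G/H$.

\emph{Step 1.} We show that
\begin{equation}\label{BetaTau}
\beta_\Fcal(\mu^{*\ell})\leq2\,\tau_n^{\,2^{-\delta}}\qquad\text{whenever }\ell\geq\delta n.
\end{equation}
For a subspace $U\subset\Fcal$ let $V(U)$ be its set of common zeros. For $j\geq1$ and a probability measure $\nu$, let $b_j(\nu)$ be the supremum of $\nu(V(U))$ over all $U$ with $\dim U\geq j$, and put $b_{\delta+1}=0$. If $U\neq0$ is stable under $G$, then $V(U)$ is empty. Otherwise its stabilizer is a proper closed subgroup. Let $\gamma,\gamma',w$ be independent, with laws $\mu^{*n},\mu^{*n},\nu$. The probability that $\gamma^{-1}U=\gamma'^{-1}U$ is then at most $\tau_n$. By the Cauchy--Schwarz inequality,
\begin{equation*}
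\Pr\bigl(\gamma w\in V(U)\bigr)^2\leq\Pr\bigl(w\in V(\gamma^{-1}U+\gamma'^{-1}U)\bigr).
\end{equation*}
Hence $b_j(\mu^{*n}*\nu)^2\leq\tau_n+b_{j+1}(\nu)$. Applying this $\delta$ times, starting from $\nu=\mu^{*(\ell-\delta n)}$, gives \eqref{BetaTau}.

\emph{Step 2.} We show that $\tau_n\to0$ at a rate depending only on $k$. Let $u=\Pi^n\mathbf 1_x$, and let $\eta_n$ be the maximum of $(1-t)t^{2n}$ on $[-1+2/k,1]$. Then $\eta_n\to0$, and the sum in \eqref{Energy} is at most $2k\eta_n$. Every subgroup of finite index in $\Gamma$ is Zariski dense, so all $\Gamma$-orbits in $G/H$ are infinite. Thus any point $y_0$ begins an infinite sequence of distinct points with $y_{i+1}\in\Sigma y_i$. Since $u$ has finite support,
\begin{equation*}
u(y_0)^2\leq\sum_i|u(y_i)^2-u(y_{i+1})^2|\leq2\|u\|_2\,(2k\eta_n)^{1/2}.
\end{equation*}
As $\|u\|_2^2\leq\max u\leq1$, we obtain $\tau_n\leq(8k\eta_n)^{1/4}$.

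\emph{Step 3.} We show that, for a small enough $\varepsilon>0$ depending only on $G$ and $k$, no unit vector $u\in\ell^2(G/H)$ satisfies $\|\sigma u-u\|_2\leq\varepsilon$ for all $\sigma\in\Sigma$. Suppose that $u$ does, and let $\nu$ be the probability measure $|u|^2$. Then $\|\sigma\nu-\nu\|_1\leq2\varepsilon$, so $\|\mu^{*\ell}*\nu-\nu\|_1\leq2\ell\varepsilon$.

Let $\gfrak$ be the Lie algebra of $G$, let $d=\dim\gfrak$, and let $\gfrak_x\neq\gfrak$ be the Lie algebra of the stabilizer of $x\in G/H$. Let $\Fcal'$ be the test space spanned by the matrix coefficients of $g\mapsto\Ad(g^{-1})$. The adjoint representation is irreducible. Hence, for $0\neq\xi\in\gfrak$, the set of $g$ with $\xi\in\gfrak_{gx}$ lies in the zero set of a nonzero element of $\Fcal'$. Therefore
\begin{equation*}
\nu(\{x:\xi\in\gfrak_x\})\leq\beta_{\Fcal'}(\mu^{*\ell})+2\ell\varepsilon.
\end{equation*}
By Steps 1 and 2 we can choose first $\ell$ and then $\varepsilon$, depending only on $G$ and $k$, so that the right side is at most $1/(2d)$.

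Now choose $x_1,\ldots,x_d$ independently with law $\nu$. As long as the intersection of the $\gfrak_{x_i}$ is nonzero, the next choice makes it smaller with probability at least $1-1/(2d)$. Thus the $G$-stable set $Y\subset(G/H)^d$ of points with finite stabilizer has $\nu^{\otimes d}$-measure at least $1/2$. The restriction $v$ of $u^{\otimes d}$ to $Y$ satisfies $\|v\|_2^2\geq1/2$ and $\|\sigma v-v\|_2\leq d\varepsilon$ for all $\sigma\in\Sigma$.

The group $\Gamma$ is not virtually solvable, so Theorem \ref{Tits} provides free generators $a,b\in\Sigma^{L_0}$, with $L_0$ depending only on $G$. The group they generate is torsion free and hence acts freely on $Y$. By \eqref{KestenIneq}, $L_0d\varepsilon\geq1/\sqrt8$. This is false for small $\varepsilon$, which completes Step 3.

By Step 3 and \eqref{Energy}, the norm of $\Pi$ is at most $1-\min(\varepsilon^2/(2k),2/k)$ for every $H$. Thus $\tau_n$ decays exponentially at a rate depending only on $G$ and $k$. The proposition follows from \eqref{BetaTau} with $n=\lfloor\ell/\delta\rfloor$.
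\end{proof}

We can now prove the theorem stated in the introduction.

\begin{proof}[Proof of Theorem \ref{MainThm}]
For (a) we use the escape argument of \cite{EMO} in its linear form. Put $\delta=\dim\Fcal_s$, and let $U_j\subset\Fcal_s$ be the subspace of functions which vanish on $\Sigma^j$. These subspaces decrease. If $U_j=U_{j+1}$, then $U_j$ is stable under left translation by $\Sigma$, and therefore by $G$. Its elements vanish at $1$, so $U_j=0$. It follows that $U_\delta=0$, which means that $\Sigma^\delta$ is in general position for $\Fcal_s$. Theorem \ref{Products}(a) with $A=B=\Sigma^\delta$ proves (a), with $L=2\delta$.

For (b), let $\mu$ be the uniform measure on $\Sigma$ and write
\begin{equation*}
\mu^{*\ell}=\mu^{*\lfloor\ell/2\rfloor}*\mu^{*\lceil\ell/2\rceil}.
\end{equation*}
Theorem \ref{Products}(b) and Proposition \ref{Escape} give $\mu^{*\ell}(\Dcal_\Lambda)\leq Ce^{-c\ell}$, with constants depending only on $G$, $s$ and $|\Sigma|$.
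\end{proof}

\begin{cor}\label{Consequences}
Let $\Sigma$ be a dense generating set of $G$.
\begin{enumerate}[(a)]
\item For each $q\geq1$ there is an $L$, depending only on $G$ and $q$, such that $\Sigma^L$ contains conjugates of elements $t_1,\ldots,t_q\in T=\GG^r$ whose $qr$ coordinates are multiplicatively independent.
\item If $\Sigma$ lies in a maximal compact subgroup of $G$, then some word in $\Sigma$, of length bounded in terms of $G$, topologically generates a maximal torus of that compact group.
\item Let $K\subset\CC$ be a number field and $S$ a finite set of its places containing the infinite ones. If $G=\SL_d$ and $\Sigma\subset\SL_d(\Ocal_S)$, then the characteristic polynomial of a random word of length $\ell$ is irreducible over $K$ with probability at least $1-Ce^{-c\ell}$, where $C,c>0$ depend only on $d$, $|S|$ and $|\Sigma|$.
\end{enumerate}
\end{cor}

\begin{proof}
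For (a), apply Theorem \ref{MainThm}(a) $q$ times with $s=qr$, each time taking $\Lambda$ to be generated by the coordinates already found. For (b), take $\Lambda=\{1\}$. The resulting word lies in a maximal torus of the compact group and is killed by no nontrivial character of that torus, so its powers are dense there. For (c), take $\Lambda=\Ocal_S^\times$, which has rank $|S|-1$. The constant term of a monic factor of the characteristic polynomial over $K$ is an $S$-unit. If the factor is proper and nonconstant, then this term is, up to sign, the value of a nontrivial character on the eigenvalues. So Theorem \ref{MainThm}(b) applies.
\end{proof}

\end{document}
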